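# Breaking the square-root barrier for Paley graphs in small characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p\equiv1\pmod 4$, we prove that the Paley graph of order $q=p^n$, with $n$ odd, has clique number $O_p(q^{\theta})$ for an explicit $\theta=\theta(p)<1/2$. Previous bounds had order $\sqrt q$. The result holds for all proper multiplicative subgroups in every fixed characteristic, and for complete bipartite subgraphs. For even $n$, we show that the subfield of order $\sqrt q$ is the only obstruction to a power saving. We also prove the conjectured classification of second largest maximal cliques in the Paley graph of order $Q^2$ for all but finitely many non-prime $Q$.

## 1. Introduction

Let $q=p^n$, and let $G$ be the subgroup of index $d\ge2$ in $\mathbb F_q^*$. We study sets $A,B\subseteq\mathbb F_q$ with

$$A-B\subseteq G\cup\{0\}.\tag{1}$$

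Let $\omega(q,d)$ be the largest size of a set $A=B$ satisfying (1). When $-1\in G$, this is the clique number of a generalised Paley graph. The case $d=2$ is the Paley graph itself. The classical bounds are

$$\omega(q,d)\le\sqrt q,\qquad \min(|A|,|B|)\le\sqrt q+1.\tag{2}$$

For non-square $q$, the clique number of the Paley graph is expected to be polylogarithmic. Lowering the exponent $1/2$ is a long-standing problem; see [CL, Y1].

### Previous results

- For prime $q$, Hanson and Petridis [HP] proved $\omega(q,2)\le\sqrt{q/2}+1$. Di Benedetto, Solymosi and White [DSW] gave another proof.
- For odd $n$, Yip [Y1, Y2] proved $\omega(q,d)\le\sqrt{q/d}+O(\sqrt{q/p})$.
- For even $n$, Yip [Y3] proved that $\omega(q,d)=\sqrt q$ exactly when $d\mid\sqrt q+1$.
- Rank arguments do better for certain subgroups of large index [BCCGX]. For $d=2$, the relevant rank is $((p+1)/2)^n$, which exceeds $\sqrt q$.

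Thus, for Paley graphs, (2) had been improved only by a constant factor.

### New results

Put $\beta=(p+1)/2$ for odd $p$, and $\beta=\sqrt2$ for $p=2$. Define

$$\rho=\log_p\beta\in[\tfrac12,1),\qquad \theta=\frac2{5-\rho}\in[\tfrac49,\tfrac12).$$

**Theorem 1.** *If $n$ is odd and (1) holds, then*

$$\min(|A|,|B|)\le14\,p^2q^{\theta}.$$

For example, the Paley graph of order $q=5^n$, with $n$ odd, has clique number at most $350\,q^{0.464}$. For every $p$ the bound is at most $14p^22^{-n/18}\sqrt q$, so it is $o(\sqrt q)$ whenever $n/\log p\to\infty$. It gives nothing new for prime fields, where the problem remains open.

When $q=Q^2$, write $\bar a=a^Q$. A *circle* is an image of $\mathbb F_Q\cup\{\infty\}$ under $\mathrm{PGL}_2(\mathbb F_q)$. The circles through $\infty$ correspond to the *lines* $\alpha\mathbb F_Q+\gamma$.

**Theorem 2.** *For each prime $p$ there are $c,K>0$ with the following property. Suppose that $q=Q^2$, that $2\le\Lambda\le q^c$, and that (1) holds with $|A|,|B|\ge Q/\Lambda$. Then $d\mid Q+1$, and all but at most $\Lambda^K$ elements of $B$ lie on one circle.*

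Together, these theorems give a dichotomy in every fixed characteristic.

**Corollary.** *For each prime $p$ there is $c>0$ such that $\omega(q,d)=O_p(q^{1/2-c})$ for all $q=p^n$ and all indices $d\ge2$, unless $q$ is a square and $d\mid\sqrt q+1$. In that case $\omega(q,d)=\sqrt q$.*

Our last result concerns the Paley graph of order $Q^2$, with $Q$ odd. Blokhuis [Bl] proved that its maximum cliques are lines. For $z\notin\mathbb F_Q$, let $K_z$ consist of $z$, its $(Q-1)/2$ neighbours in $\mathbb F_Q$, and also $\bar z$ if $Q\equiv3\pmod4$. Put

$$K_z'=\{0\}\cup\{1/(a-z):a\in K_z,\ a\ne z\}.$$

These are maximal cliques [BEHW, GKSV]. Their size is $(Q+1)/2$ if $Q\equiv1\pmod4$, and $(Q+3)/2$ otherwise. Baker, Ebert, Hemmeter and Woldar conjectured that this is the second largest size of a maximal clique. The strong form of the conjecture adds that, for $Q\ge25$, these are the only two orbits of that size. It has been checked for $Q\le109$ [BGSY].

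**Theorem 3.**

(a) *For all but finitely many odd non-prime prime powers $Q$, including all those with $p\ge61$, every clique with at least $(Q+1)/2$ vertices lies in a line or in an automorphic image of $K_z$ or $K'_z$. So the strong conjecture holds for these $Q$.*

(b) *For every odd prime $Q$, every clique with more than $(Q+3)/2$ vertices lies in a line.*

Part (b) proves the size conjecture for primes $Q\equiv3\pmod4$ and misses it by one for primes $Q\equiv1\pmod4$. We do not prove the two-orbit statement for primes.

### Method

Hanson and Petridis count the zeros of polynomials built from $\sum_b c_b(X-b)^{|G|+M}$, with Vandermonde weights $c_b$. Kalmynin [Ka] and Rudnev and Tyrrell [RT] turn these polynomials into exact identities and compare coefficients to *transfer* algebraic information. Their identities require the extremal situation $|A||B|=|G|$.

We obtain transfer identities far from that situation by making the exponent divisible by a large power of $p$. They express monomials in one block of Frobenius conjugates through the complementary block. Two transfers place a large space of polynomial functions inside a much smaller space. This forces $A$ onto a curve of low degree.

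## 2. The transfer lemma

Assume (1). For $z\in\mathbb F_q$ write $z_i=z^{p^i}$, with indices taken modulo $n$. Let $x_i:A\to\mathbb F_q$ be the function $a\mapsto a_i$, and put $x=x_0$.

For $\mathbb F_q$-spaces $V,W$ of functions on $A$, let $VW$ be the span of their pointwise products. This product is commutative and associative, respects inclusions, and satisfies $\dim VW\le\dim V\dim W$. Write

$$[f]_r=\operatorname{span}(1,f,\dots,f^r).$$

Call $\delta=(\delta_i)_{i\in\mathbb Z/n}$ *admissible* if it is the string of base-$p$ digits of $j|G|$ for some $1\le j\le d-1$. Admissible strings are permuted by cyclic shifts and by the complement $\delta'_i=p-1-\delta_i$. For an integer interval $I=[i,j)$, define

$$H_I=\prod_{s\in I}[x_s]_{\delta_s},\qquad H'_I=\prod_{s\in I}[x_s]_{\delta'_s},\qquad F_I=H_IH'_I=[x_i]_{p^{j-i}-1}.$$

All these spaces contain $1$, so they increase with $I$.

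Let $w$ be least with $p^w\ge5$. Then $w\le3$ and $p^{w-1}\le4$.

**Lemma 4 (transfer).** *Let $I=[i,j)$ have length $\ell$, where $3\le\ell<n$ and $p^\ell<|B|$. Let $\delta$ be admissible, with $\delta_i,\dots,\delta_{i+w-1}$ not all equal to $p-1$. Then there is a space $S$ with $\dim S\le8$ such that*

$$H_I\subseteq S\,H'_{[j,i+n)}.$$

*Proof.* For $z\in G\cup\{0\}$ we have

$$z_i\prod_{s\in I}z_s^{\delta_s}=z_j\prod_{s\in[j,i+n)}z_s^{\delta'_s}.\tag{3}$$

This is clear for $z=0$. For $z\in G$, multiply both sides by $\prod_{s\in I}z_s^{\delta'_s}$. The left side becomes $z_i^{p^\ell}=z_j$. The right side also becomes $z_j$, because $\delta'$ is admissible.

The left side of (3) is $z_i^M$, where

$$M=1+\sum_{s\in I}\delta_sp^{s-i}\le p^\ell<|B|.$$

The elements $b_i$, for $b\in B$, are distinct. So for each $0\le u\le M$, solving a Vandermonde system gives weights $c_b$ with

$$\sum_{b\in B}c_b(X-b_i)^M=\binom MuX^u.$$

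Applying (3) to $z=a-b$ gives the following identity of functions on $A$:

$$\binom Mu x_i^u=\sum_{b\in B}c_b(x_j-b_j)\prod_{s\in[j,i+n)}(x_s-b_s)^{\delta'_s}.$$

Its right side lies in $[x_j]_1H'_{[j,i+n)}$.

Let $v<w$ be least with $\delta_{i+v}\ne p-1$. The digits of $M$, starting from the lowest, are $v$ zeros followed by $\delta_{i+v}+1,\delta_{i+v+1},\dots,\delta_{j-1}$. By Lucas's theorem, $\binom Mu\not\equiv0\pmod p$ for every monomial $x_i^u$ in the defining spanning set of $H_{[i+v,j)}$. Hence

$$H_{[i+v,j)}\subseteq[x_j]_1H'_{[j,i+n)}.$$

Take $S=H_{[i,i+v)}[x_j]_1$, whose dimension is at most $2p^v\le8$. ∎

## 3. Transferring twice

From now on put $e=\lfloor n/2\rfloor$ and $y=x_e$.

**Proposition 5.** *Let $3\le\ell\le e$, $1\le t\le\ell$ and $|B|>p^\ell$. The functions $x^iy^j$ on $A$, with $0\le i,j<p^t$, span a space of dimension less than*

$$128\,\beta^{\ell-t}p^{\,n-2\ell+t}.$$

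*Proof.* Put $k=\ell-t$. We first choose an admissible $\delta$ such that:

1. $\delta'_0,\dots,\delta'_{w-1}$ are not all $p-1$;
2. $\delta_{-k},\dots,\delta_{-k+w-1}$ are not all $p-1$;
3. $\prod_{t\le s<\ell}(\delta'_s+1)\le\beta^k$.

For $d=2$, every digit is $(p-1)/2$ and there is nothing to choose.

In general, if the top $w$ digits of $j|G|$ vanish, then $p^wj|G|<q-1$, so $j\le(d-1)/5$. By shifting and complementing, each of conditions 1 and 2 fails for at most a fifth of the admissible strings. Also $(\delta_s+1)(\delta'_s+1)\le\beta^2$ for every $s$. Thus each string or its complement satisfies condition 3, and at least half of the strings do. Since $1/2>2/5$, a suitable $\delta$ exists.

Lemma 4, applied to $\delta'$ and then to $\delta$, gives

$$H'_{[0,\ell)}\subseteq S_1H_{[\ell,n)},\qquad H_{[-k,t)}\subseteq S_2H'_{[t,n-k)},$$

with $\dim S_1,\dim S_2\le8$. Since $H_{[n-k,n)}=H_{[-k,0)}$, we obtain

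$$\begin{aligned}
F_{[0,t)}&\subseteq H_{[0,t)}H'_{[0,\ell)}\\
&\subseteq S_1H_{[0,t)}H_{[\ell,n)}\\
&=S_1H_{[-k,t)}H_{[\ell,n-k)}\\
&\subseteq S_1S_2H'_{[t,n-k)}H_{[\ell,n-k)}\\
&=S_1S_2H'_{[t,\ell)}F_{[\ell,n-k)}.
\end{aligned}$$

The interval $[\ell,n-k)$ contains $[e,e+t)$ and has length $n-2\ell+t$. With $R=p^{n-2\ell+t}$, it follows that

$$F_{[0,t)}F_{[e,e+t)}\subseteq S_1S_2H'_{[t,\ell)}[x_\ell]_{2R-2}.$$

The left side is the span in the statement. By condition 3, the right side has dimension less than $64\beta^k\cdot2R$. ∎

## 4. Odd degree: proof of Theorem 1

The next lemma is a version of the twisted zero estimate proved in characteristic two by Breuillard, Green and Tao [BGT].

**Lemma 6.** *Let $n=2e+1$. Let $f\in\overline{\mathbb F}_p[X,Y]$ be nonzero, of degree $a$ in $X$ and $b$ in $Y$. Then $f(z,z^{p^e})=0$ has at most $pa^2+b^2$ solutions $z\in\mathbb F_q$.*

*Proof.* The bound is superadditive in $(a,b)$, so we may assume that $f$ is irreducible. If $ab=0$, then $f$ is linear in one variable and there is at most one solution. Assume $ab>0$.

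Let $f^\sigma$ be obtained by raising the coefficients of $f$ to the power $p^{e+1}$. Raising the equation to that power shows that each solution also gives a zero $(z,z^{p^e})$ of

$$f^*(X,Y)=f^\sigma(Y^p,X).$$

This polynomial has bidegree $(b,pa)$. If $f\nmid f^*$, Bézout's theorem on $\mathbb P^1\times\mathbb P^1$ gives at most $pa^2+b^2$ common zeros.

Suppose that $f\mid f^*$. Write $\Bbbk=\overline{\mathbb F}_p$, and let $L=\Bbbk(X,Y)$ be the function field of $f=0$. Then

$$[L:\Bbbk(X)]=b,\qquad[L:\Bbbk(Y^p)]=pa.$$

The subfield $L'=\Bbbk(Y^p,X)$ is the function field of the irreducible curve $f^\sigma=0$, with $Y^p$ as its first coordinate. Therefore

$$[L':\Bbbk(X)]=a,\qquad[L':\Bbbk(Y^p)]=b.$$

For $\nu=[L:L']$ we get $b=\nu a$ and $pa=\nu b$. Thus $p=\nu^2$, which is impossible. ∎

*Proof of Theorem 1.* Put $N=\min(|A|,|B|)$ and suppose that $N>14p^2q^\theta$. By (2), we have $n\ge5$ and $p^4<N\le p^{e+1}$.

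Choose $\ell$ with $p^\ell<N\le p^{\ell+1}$, and let $t$ be largest with $(p+1)p^{2t}\le N$. Then $4\le\ell\le e$ and $1\le t\le\ell$. Moreover,

$$p^\ell\ge N/p,\qquad p^{2t}>2N/(3p^3).$$

By Lemma 6, the $p^{2t}$ functions in Proposition 5 are linearly independent on $A$. The proposition therefore gives

$$128q>p^{(1+\rho)t+(2-\rho)\ell}
>\Big(\frac{2N}{3p^3}\Big)^{(1+\rho)/2}\Big(\frac Np\Big)^{2-\rho}
\ge\frac{2}{3p^4}N^{1/\theta}.$$

Hence $N<(192p^4q)^\theta<14p^2q^\theta$, a contradiction. ∎

## 5. Even degree: proof of Theorem 2

Implied constants in this section depend only on $p$. Since $2\le\Lambda\le q^c$, taking $c$ small makes each quantity $\Lambda^{O(1)}$ below smaller than $Q^{1/10}$.

### Step 1: a curve containing many points

Choose $\ell$ with $p^\ell<Q/\Lambda\le p^{\ell+1}$, so that $p^{n-2\ell}\le(p\Lambda)^2$. Let $k$ be least with $(p/\beta)^k\ge128(p\Lambda)^2$. Then $p^k=\Lambda^{O(1)}$. Put

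$$t=\ell-k,\qquad r=p^t,\qquad D=4p^k.$$

For small $c$ we have $\ell\ge3$ and $t\ge1$.

Shrink $A$ to exactly $p^\ell$ elements, and identify $a\in A$ with the point $(a,\bar a)$. The bound in Proposition 5 is at most $p^\ell$. So for some $a_0\in A$, the indicator function of $a_0$ on $A$ is not given by a polynomial of total degree less than $r$.

We claim that some curve of degree at most $D$ contains at least $r/2$ points of $A$. Suppose not, and start with $T=A\setminus\{a_0\}$. While $|T|\ge r/2$, the evaluations at points of $T$ span the dual of the space of polynomials of degree at most $D$. Use them to extend evaluation at $a_0$ to a basis. The dual basis contains a polynomial equal to $1$ at $a_0$ and vanishing at $D(D+3)/2$ points of $T$. Delete those points and repeat.

When fewer than $r/2$ points remain, use a factor $X-a$ for each of them. The product of all these polynomials vanishes on $A\setminus\{a_0\}$ but not at $a_0$. Its degree is less than $2p^\ell/D+r/2=r$. This contradiction proves the claim.

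Consequently some absolutely irreducible curve $Z$ of degree at most $D$ contains $M$ points of $A$, where

$$M\ge r/(2D)\ge Q\Lambda^{-O(1)}.$$

Give the plane the $\mathbb F_Q$-structure with Frobenius map $(X,Y)\mapsto(Y^Q,X^Q)$. Its rational points are the pairs $(a,\bar a)$ with $a\in\mathbb F_q$. Since $M>D^2$, Bézout's theorem shows that $Z$ equals its Frobenius image. So $Z$ is defined over $\mathbb F_Q$.

Let $\widetilde Z$ be its smooth projective model, which has genus $O(D^2)$. The functions $X,Y$ are conjugate over $\mathbb F_Q$ and generate the geometric function field. Hence both are nonconstant and separable, and they have the same degree.

Let $\Omega$ consist of their poles and ramification points, together with the points of $\widetilde Z$ above singularities of $Z$. By Riemann–Hurwitz and the genus formula, $|\Omega|=O(D^2)$.

### Step 2: the curve is a circle

Let $\chi$ be a character of $\mathbb F_q^*$ with kernel $G$, and put $\chi(0)=0$. We use Weil's bound in the following form.

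> Let $f\in\mathbb F_q(\widetilde Z)^*$ have conjugate $\bar f$. Suppose that $\chi^{v_P(f)+Qv_P(\bar f)}\ne1$ at some geometric point $P$. Then the sum of $\chi(f)$ over the $\mathbb F_Q$-points where $f$ is finite and nonzero is $O((g+s)\sqrt Q)$. Here $g$ is the genus and $s$ counts the zeros and poles of $f$ and $\bar f$.

This is the Riemann hypothesis for the rank-one sheaf attached to $\chi$ by the Lang torsor of $\operatorname{Res}_{\mathbb F_q/\mathbb F_Q}\mathbb G_m$, pulled back by $f$; see [De] and compare [Kz]. Over $\mathbb F_q$ it becomes the tame Kummer sheaf of $\chi(f)\chi^Q(\bar f)$. The hypothesis says that this sheaf is ramified at $P$.

Call $b\in B\setminus X(\Omega)$ *active* if some zero $P$ of $X-b$ satisfies

$$\chi^{1+Qv_P(Y-\bar b)}\ne1.$$

For such $b$ and $P$, Weil's bound applies to $f=(X-b)/(X-b')$ whenever $b'\ne b$ and $\overline{b'}\ne Y(P)$. This excludes at most two values of $b'$.

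The affine curve $Z$ has at most $DQ$ rational points. Passing between $Z$ and $\widetilde Z$ changes $O(D^2)$ terms in each character sum. If there are $J\ge1$ active elements, then (1) and expansion of the square give

$$M(J-1)^2\le\sum_{(a,\bar a)\in Z}\Big|\sum_{b\text{ active}}\chi(a-b)\Big|^2
\le2JDQ+O(J^2D^2\sqrt Q).$$

Since $M\ge Q\Lambda^{-O(1)}$, it follows that $J\le\Lambda^{O(1)}$.

Thus all but $\Lambda^{O(1)}$ elements of $B$ are outside $X(\Omega)$ and not active. In particular, such an element $b$ exists. Each zero $P$ of $X-b$ is simple and has $v_P(Y-\bar b)\in\{0,1\}$. Because $\chi\ne1$, this valuation must be $1$, and $\chi^{1+Q}=1$. Hence $d\mid Q+1$.

Every zero of $X-b$ therefore lies above $(b,\bar b)$, which is a nonsingular point of $Z$. So there is exactly one zero, and both $X$ and $Y$ have degree one. Thus $Y=\mu(X)$ for a Möbius map $\mu$, and $\bar b=\mu(b)$ for all the elements $b$ under consideration. Their cross-ratios are fixed by conjugation, so they lie on a circle. ∎

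## 6. Second largest cliques: proof of Theorem 3

Let $Q=p^e$ be odd, and put $m=(Q+1)/2$ and $h=(p-1)/2$. Let $C$ be a clique in the Paley graph of order $Q^2$. Euler's criterion gives

$$(a-b)^m=(\bar a-\bar b)^m\qquad(a,b\in C).\tag{4}$$

### Proof of (b)

Suppose that $Q=p$ and $|C|\ge m+2$. For an $(m+1)$-subset $S\subseteq C$, take the Hanson–Petridis weights

$$c_S(b)=\prod_{b'\in S\setminus\{b\}}(b-b')^{-1}.$$

Since $m<p$, these are the unique weights with $\sum_b c_S(b)(b-X)^m=1$.

By (4), the polynomial $\sum_b c_S(b)(\bar b-Y)^m-1$ has more than $m$ roots, so it is zero. Conjugating and using uniqueness gives $c_S(b)\in\mathbb F_Q$.

For distinct $a,b,b'\in C$, choose $S$ containing $a,b$ but not $b'$. Let $S'$ be obtained by replacing $b$ with $b'$. Then

$$\frac{a-b}{a-b'}=\frac{c_{S'}(a)}{c_S(a)}\in\mathbb F_Q.$$

Hence $C$ lies in a line. ∎

### Reduction of (a) to finding a circle

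**Lemma 7.** *Let $Q\ge9$. If a circle contains more than $(\sqrt Q+1)^2/4$ points of $C$, then $C$ lies in a line or in an automorphic image of $K_z$ or $K_z'$.*

*Proof.* Call three distinct points of $\mathbb P^1(\mathbb F_q)$, represented by vectors $u_1,u_2,u_3$, *coherent* if

$$\det(u_1,u_2)\det(u_2,u_3)\det(u_3,u_1)$$

is a square. A set $C$ is a clique exactly when every triple in $\widehat C=C\cup\{\infty\}$ is coherent. A Möbius map preserves coherence if its determinant is a square, and reverses it otherwise. All triples in $\mathbb P^1(\mathbb F_Q)$ are coherent.

Choose a Möbius map $\tau$ taking the given circle to $\mathbb P^1(\mathbb F_Q)$ and one of its points in $\widehat C$ to $\infty$. If the circle contains $\infty$, require $\tau(\infty)=\infty$. This map takes a coherent triple to a coherent triple, so $C'=\tau(\widehat C)\setminus\{\infty\}$ is a clique.

Suppose that $C'\setminus\mathbb F_Q$ contains two non-conjugate elements, with minimal polynomials $f_1,f_2$ over $\mathbb F_Q$. Let $\eta$ be the quadratic character of $\mathbb F_Q$. An element of $\mathbb F_q$ is a square exactly when its norm is a square in $\mathbb F_Q$. Hasse's bound therefore gives

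$$4|C'\cap\mathbb F_Q|\le\sum_{u\in\mathbb F_Q}\big(1+\eta(f_1(u))\big)\big(1+\eta(f_2(u))\big)\le Q-3+2\sqrt Q.$$

The circle then contains at most $(\sqrt Q+1)^2/4$ points of $\widehat C$, contrary to the hypothesis.

Conjugates $z,\bar z$ are adjacent exactly when $Q\equiv3\pmod4$. Thus $C'\subseteq\mathbb F_Q$ or $C'\subseteq K_z$ for some $z$. If $\tau$ fixes $\infty$, it is a graph automorphism and we are done. Otherwise we may take $z=\tau(\infty)$. Then $a\mapsto1/(\tau(a)-z)$ is a graph automorphism carrying $C$ into $K_z'$. ∎

Affine maps over $\mathbb F_Q$ show that the orbits of $K_z$ and $K_z'$ do not depend on $z$. They are distinct for $Q\ge9$. Indeed, $K_z$ has $(Q-1)/2$ collinear points, whereas all but at most one point of $K_z'$ lie on a circle missing $\infty$.

Now assume $|C|\ge m$. For fixed $p$ and large $e$, Theorem 2 with $\Lambda=2$ verifies the hypothesis of Lemma 7. To finish (a), it suffices to verify that hypothesis whenever $p\ge61$ and $e\ge2$.

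### The case $p\ge61$, $e\ge2$

Use the notation of Section 2, with $A=C$ and all digits equal to $h$. Put $U_i=[x_i]_1H_{[i,i+e)}$. By Vandermonde and Lucas, $U_i$ is spanned by $1$ and the functions $(x_i-b_i)^m$ for $b\in C$. So (4) gives the exact transfer identity

$$U_i=U_{i+e}.$$

Define

$$\nu=(h+1)^{e-2},\qquad V_b=[x]_1H_{[0,e-1)}[x_{e-1}]_b,\qquad W_b=V_b[y]_1,$$

and let $\phi(b)=\dim W_b$. Multiplication by $x_{e-1}$ maps $W_b/W_{b-1}$ onto $W_{b+1}/W_b$, so $\phi$ is concave.

Since $V_h=U_0=U_e$, we have $\phi(h)\le(h+3)(h+1)\nu$. On the other hand, two transfers give

$$V_p=U_e[x_{e-1}]_{h+1}\supseteq U_{e-1}[x_{-1}]_h=U_{-1}[x_{-1}]_h=[x_{-1}]_pH_{[0,e-1)}.$$

This space contains $x_{-1}^{i+pj}$ whenever $0\le i<p$ and $j<p^{e-1}$ has all digits at most $h$. All but $h$ of these exponents are below $m$. Since $x_{-1}$ takes at least $m$ distinct values,

$$\phi(p)\ge p(h+1)\nu-h.$$

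Concavity and integrality now give $\phi(h+1)-\phi(h)\ge(h-2)\nu$. Using concavity again,

$$\phi(b)\le\big(6h+3+b(h-2)\big)\nu\qquad(0\le b\le h).\tag{5}$$

Consider polynomials in $Z_0,\dots,Z_{e-1}$ of degree at most $a$ in $Z_0$, at most $b$ in $Z_{e-1}$, and at most $h$ in each other variable. Let $\mathcal R(a,b)$ be the space of pairs $(f,g)$ of such polynomials for which $f=yg$ on $C$ after substituting $Z_i=x_i$. For $a\le h+1$, rank–nullity gives

$$\dim\mathcal R(a,b)\ge2(a+1)(b+1)\nu-\phi(b).$$

By (5), there is a nonzero pair $(f_0,g_0)\in\mathcal R(h-1,4)$, and

$$\dim\mathcal R(h+1,h-5)\ge(h^2-3h-29)\nu.\tag{6}$$

A nonzero polynomial of degree less than $p$ in every variable and less than $h$ in $Z_{e-1}$ cannot vanish on $C$. Indeed, substituting $Z_i=X^{p^i}$ gives a nonzero polynomial of degree less than $m$. It follows that $g_0\ne0$, and that $fg_0=gf_0$ for every $(f,g)\in\mathcal R(h+1,h-5)$.

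Write $(f_0,g_0)=\gamma\,(f_1,g_1)$ with $f_1,g_1$ coprime. Every pair in $\mathcal R(h+1,h-5)$ is then a polynomial multiple of $(f_1,g_1)$. Put $d_i=\max(\deg_{Z_i}f_1,\deg_{Z_i}g_1)$. If $\sum_i d_i\ge2$, counting the possible multipliers gives

$$\dim\mathcal R(h+1,h-5)\le(h+2)(h-4)\nu\Big(1-\frac1{h+2}\Big)^2<(h^2-4h+1)\nu.$$

This contradicts (6), because $h\ge30$. So $f_1,g_1$ involve at most one variable $Z_i$, and have degree at most one.

The factor $\gamma$ vanishes at fewer than $5Q/p$ points of $C$. Hence at least $m-5Q/p$ points $a\in C$ satisfy

$$a^Qg_1(a^{p^i})=f_1(a^{p^i}).$$

If $Z_0$ does not occur in $f_1,g_1$, we may take $i\ge1$. This is then a nonzero equation of degree at most $Q/p+1$ in $a^{p^i}$, which has too few solutions. So $Z_0$ occurs, and these points satisfy $\bar a=\mu(a)$ for the Möbius map $\mu=f_1/g_1$. They therefore lie on a circle.

Finally,

$$m-5Q/p>0.41\,Q>(\sqrt Q+1)^2/4,$$

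so Lemma 7 applies. This proves Theorem 3. ∎
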